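\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Inc}{Inc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Tor}{Tor}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Noetherianity and tree-like symmetry]{Noetherianity for infinite-dimensional varieties\\ with tree-like symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Draisma, Eggermont, Krone, and Leykin proved that monomial maps equivariant under the infinite symmetric group have, up to symmetry, finitely generated kernels and Noetherian images. We determine all oligomorphic group actions on the target variables for which this is true. Each of the two conclusions holds precisely when the action is \emph{tree-like}, that is, when its closure contains the automorphism group of an infinitely branching tree of finite height. For all these actions we also show that over a $\QQ$-algebra the map need not be monomial.

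The positive results come from exchange relations among generators and a colouring argument. The converse uses the model theory of monadic stability, and the same construction answers two questions of the four authors about the monoid of increasing maps.
\end{abstract}

\maketitle

\section{Introduction and main result}\label{sec:intro}

Many sequences of parameterized varieties, in algebraic statistics and elsewhere, have a limit with infinitely many coordinates and a large symmetry group. Uniform bounds on their equations then come from finiteness theorems for the limit. The basic such theorem says that the polynomial ring in the entries of a $k\times\NN$-matrix is Noetherian up to column permutations \cite{Cohen,AH,HS}. Draisma, Eggermont, Krone, and Leykin \cite{DEKL} extended it to equivariant \emph{monomial} maps into this ring: up to symmetry, their kernels are finitely generated and their images are Noetherian. Krone \cite{Krone} later found finite equivariant Gr\"obner bases of these kernels for certain monomial orders. For maps that are not monomial, Draisma, Eggermont, Farooq, and Meier \cite{DEFM} proved set-theoretic versions of both conclusions, and conjectured that the kernel is finitely generated. For other groups, work has concentrated on Noetherianity of the polynomial ring itself \cite{LS,GL}.

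In this paper we determine the group actions for which the theorem of \cite{DEKL} is true, and for all of them we remove the monomial hypothesis in characteristic zero.

We write $\NN=\{0,1,\ldots\}$ and $[k]=\{1,\ldots,k\}$, and we fix a non-zero commutative Noetherian ring $R$. Homomorphisms are $R$-algebra homomorphisms, and a \emph{monomial map} sends variables to monomials. A ring on which a monoid $G$ acts is \emph{$G$-Noetherian} if its $G$-stable ideals satisfy the ascending chain condition. A set $Z$ with an action of a group $G$ is \emph{oligomorphic} if $G$ has finitely many orbits on every $Z^n$.

Let $T=T_h$ be the rooted tree of words of length at most $h$ over $\NN$, in which the children of $v$ are the words $vj$. Its automorphism group $W=W_h$ is the $h$-fold wreath power of $\Sym(\NN)$. We call a $G$-set $Z$ \emph{tree-like} if it can be identified with a finite disjoint union $\NN^{h_1}\sqcup\cdots\sqcup\NN^{h_k}$ of levels of some $T_h$, in such a way that each element of $W_h$ agrees on each finite subset of $Z$ with an element of $G$. The setting of \cite{DEKL} is $h=h_1=\cdots=h_k=1$.

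\begin{thm}[Main Theorem]\label{thm:main}
For a countable oligomorphic $G$-set $Z$, the following are equivalent.
\begin{enumerate}
\item $Z$ is tree-like.
\item For every oligomorphic $G$-set $Y$ and every equivariant monomial map $\phi:R[Y]\to R[Z]$, the ideal $\ker\phi$ is generated by finitely many $G$-orbits.
\item For all such $Y$ and $\phi$, the ring $\im\phi$ is $G$-Noetherian.
\end{enumerate}
If $Z$ is tree-like and $R$ contains $\QQ$, then \textup{(2)} and \textup{(3)} hold for all equivariant homomorphisms $\phi$, monomial or not.
\end{thm}

We prove Noetherianity for a smaller supply of symmetries. Let $\Inc(\NN)$ be the monoid of strictly increasing maps $\NN\to\NN$. Let $\Pi$ be the monoid of maps $\pi:T\to T$ that fix the root and satisfy $\pi(vj)=\pi(v)\pi_v(j)$ for suitable $\pi_v\in\Inc(\NN)$. Both $W$ and $\Pi$ act, through the second index, on
\[ P:=R[z_{i,v}\mid i\in[k],\ v\in T]. \]

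\begin{thm}\label{thm:tree}
Let $A\subseteq P$ be the subalgebra generated by the $W$-orbits of finitely many polynomials. If these polynomials are monomials, or if $R$ contains $\QQ$, then $A$ is $\Pi$-Noetherian.
\end{thm}

For $h=1$ we have $\Pi=\Inc(\NN)$. The sets $Y$ in \cite{DEKL} are oligomorphic, and each $\Sym(\NN)$-orbit in their rings $R[Y]$ is a finite union of $\Inc(\NN)$-orbits. So our two theorems contain the main theorem of \cite{DEKL}, which we do not use. We make three comments on the hypotheses.

\begin{enumerate}
\item Nothing is lost by taking $Z$ oligomorphic. If $R[Z]$ is $G$-Noetherian, then the ideal generated by all monomials of degree $n$ is generated by finitely many orbits, so $G$ has finitely many orbits on $Z^n$.

\item Noetherianity of $R[Z]$ does not suffice. Over a field it holds for $Z=\QQ$ with its order-preserving bijections (see \cite{GL}). But this $Z$ is not tree-like, since no group element interchanges two points.

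\item The condition $\QQ\subseteq R$ cannot be omitted. By a theorem of Krasilnikov reported in \cite[Section 1]{DEKL}, the $2\times2$-minors of a $2\times\NN$-matrix generate a ring that is not $\Sym(\NN)$-Noetherian in characteristic $2$.
\end{enumerate}

Our results have the following consequences.

\begin{enumerate}
\item By the classification of Lachlan and Bodor \cite{Lachlan,Bodor}, the tree-like sets are the $\omega$-categorical \emph{monadically stable} structures; see Section~\ref{sec:converse}. The Main Theorem thus characterizes this class by finiteness of Markov bases.

\item The case $h=1$ proves the $\Sym(\NN)$-form of the conjecture in \cite{DEFM} in characteristic zero. It applies to the $k$-factor model $y_{vw}\mapsto\sum_{i\in[k]}z_{i,v}z_{i,w}$, $v\neq w$, whose finiteness was asked about in \cite{DSS} and proved for $k=2$ in \cite{BD} and set-theoretically in \cite{Draisma}. The case $h=2$ applies, for instance, to the same map with $v,w\in\NN^2$ having different first letters, which is factor analysis with block-diagonal noise.

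\item The last remark of \cite{DEKL} asks whether kernels remain finitely generated for monomial maps that are only $\Inc(\NN)$-equivariant. Section 5 of that paper, and also \cite{Krone}, leave open whether symmetric toric ideals have finite equivariant Gr\"obner bases for all compatible monomial orders. Both answers are negative.
\end{enumerate}

Section~\ref{sec:reduction} reduces the positive results to one step of an induction along the levels of $T$. For that step, Section~\ref{sec:relations} constructs generators that satisfy exchange relations, and Section~\ref{sec:noeth} derives Noetherianity from such relations. Section~\ref{sec:converse} treats sets that are not tree-like, and Section~\ref{sec:example} answers the two questions on $\Inc(\NN)$.

\section{Reduction to a single level of the tree}\label{sec:reduction}

Subtrees of $T$ always contain the root. An \emph{embedding} of a finite subtree $U$ is an injection $U\to T$ that fixes the root and sends children to children. Every embedding extends to an element of $W$. Hence $T$ is an oligomorphic $W$-set, and each element of $\Pi$ agrees on each finite set with an element of $W$.

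Until the end of Section~\ref{sec:noeth} we are either in the \emph{rational case}, where $\QQ\subseteq R$, or in the \emph{monomial case}, where all algebra generators are monomials. The number $k$ is arbitrary, and we add new rows of variables to $P$ as needed.

\begin{prop}\label{prop:reduction}
Theorem~\ref{thm:tree} implies all assertions of the Main Theorem about tree-like $Z$.
\end{prop}

\begin{proof}
Regard $R[Z]$ as a subring of $P$. The differences $y-y'$ with $\phi(y)=\phi(y')$ form finitely many $G$-orbits, so we may assume that $\phi$ is injective on $Y$. The $G$-orbit of a polynomial is parameterized by the $G$-orbit of the tuple of its variables, which is a finite union of $W$-orbits. Thus $W$ acts on $Y\cong\phi(Y)$ with finitely many orbits, and every $W$-orbit in $R[Y]$ or $R[Z]$ lies in a $G$-orbit. We may therefore take $G=W$, and Theorem~\ref{thm:tree} shows that $\im\phi$ is $W$-Noetherian.

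For the kernel we first pass to modules. Call a $W$-set \emph{small} if it has finitely many orbits and each element is fixed by the pointwise stabilizer of a finite subtree. The set $Y$ is small, and so are its powers because $T$ is oligomorphic. We claim that, for $A$ as in Theorem~\ref{thm:tree} and $X$ small, the $W$-stable submodules of the free $A$-module $AX$ satisfy the ascending chain condition. Taking finite sums and quotients, we may assume that $X$ is the set of embeddings of a finite subtree $U$. Add a row of variables $x_{u,v}$ for each $u\in U$, and put $x_e:=\prod_{u\in U}x_{u,e(u)}$ for $e\in X$. The algebra $A[x_e\mid e\in X]$ is $W$-Noetherian by Theorem~\ref{thm:tree}. It is graded, with $A$ in degree $0$ and $AX$ in degree $1$, and a submodule of $AX$ is the degree-one part of the ideal it generates. This proves the claim.

The ideal $\ker\phi$ is obtained by setting $y_0=1$ in the kernel of the map $y_0\mapsto\tau$, $y\mapsto\tau\phi(y)$, where $\tau$ is a new variable at the root. So we may assume that $I:=\ker\phi$ is homogeneous. Put $A:=\im\phi$. We now use the Koszul complex, as in \cite{Snowden}: the module
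\[ I/(Y)I=\Tor_1^{R[Y]}(A,R) \]
is a quotient of a $W$-stable submodule of $AY$. By the claim it is generated by finitely many orbits. As it is annihilated by $Y$, it vanishes above some degree $D$, and so $I$ is generated by $I_{\leq D}$. Finally, apply the claim to the algebra $R$ and the small set of monomials in $Y$ of degree at most $D$. It shows that $I_{\leq D}$ is spanned by finitely many orbits.
\end{proof}

The induction for Theorem~\ref{thm:tree} starts from the following standard fact; compare the treatment of lexicographic products in \cite{GL}. Well-order $T$ by length and then lexicographically. Order the variables $z_{i,v}$ by $v$ and then by $i$, and compare two monomials at the largest variable where their exponents differ. This is a well-order on monomials that is preserved by multiplication and by $\Pi$.

\begin{lm}\label{lm:P}
The ring $P$ is $\Pi$-Noetherian.
\end{lm}

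\begin{proof}
Write $\mu\preceq\nu$ if $\pi\mu$ divides $\nu$ for some $\pi\in\Pi$. Given a monomial order as above, it suffices that $\preceq$ be a well-partial-order; see \cite{AH,HS} or \cite[Section 4]{DEKL}. A monomial over $T_h$ consists of a vector in $\NN^k$ at the root and a finite sequence of monomials over $T_{h-1}$. So this follows by induction on $h$ from Dickson's Lemma and Higman's Lemma \cite{Higman}.
\end{proof}

A polynomial \emph{has stem $s$} if there is an $\omega\in\NN^s$ such that it involves only variables at $\omega$, at ancestors of $\omega$, and at descendants of $\omega$. Let $(N_s)$ be the statement of Theorem~\ref{thm:tree}, for all $k$, for polynomials with stem $s$. Then $(N_0)$ is the full theorem. If $f$ has stem $h$, then $gf$ depends only on the leaf $g\omega$, for $g\in W$. An algebra generated by finitely many such orbits is an equivariant quotient of a ring of the form $P$, so $(N_h)$ holds by Lemma~\ref{lm:P}.

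It remains to deduce $(N_s)$ from $(N_{s+1})$. \emph{In the next two sections we fix $s<h$, assume $(N_{s+1})$, and let $A$ be generated by the orbits of finitely many polynomials with stem $s$.}

\section{Exchange relations among generators}\label{sec:relations}

Choose a finite subtree $U\subseteq T_{h-s-1}$ so large that, in each of the given polynomials, all variables strictly below $\omega$ sit at vertices $\omega ju$ with $j\in\NN$ and $u\in U$. A \emph{letter} at $\omega\in\NN^s$ is an injection $e:U\to T$ that sends the root to a child $|e|$ of $\omega$ and children to children. We call $|e|$ its \emph{position}.

A \emph{form} with a finite non-empty set $S$ of \emph{slots} is a polynomial $F(x_0;(x_l)_{l\in S})$ over $R$. Here $x_0$ is a tuple of indeterminates indexed by $[k]\times\{0,\ldots,s\}$, and each $x_l$ is a tuple indexed by $[k]\times U$. In the monomial case, forms are required to be monomials. Given a tuple $\alpha=(\alpha_l)_{l\in S}$ of letters at the same $\omega$, define $F(\alpha)\in P$ by substituting the variables on the path from the root to $\omega$ for $x_0$, and $(z_{i,\alpha_l(u)})_{i,u}$ for $x_l$. Then $gF(\alpha)=F(g\alpha)$ for $g$ in $W$ or $\Pi$.

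The tuples with distinct positions form a single $W$-orbit. So $A$ is generated by the values of finitely many forms at all tuples with distinct positions. As observed in \cite{DEFM}, these values are entries of a tensor of bounded rank: for some $r$ we can write
\begin{equation}\label{eq:rank}
F=\sum_{a\in[r]^S}F_a(x_0)\prod_{l\in S}f_{l,a_l}(x_l),
\end{equation}
with $r=1$ in the monomial case. The difficulty is that the entries with repeated positions are missing. The next definition lets us remove the distinctness condition gradually.

\begin{de}
A \emph{system} $\Theta$ is a finite family of forms $F_\theta$, each equipped with a number $\cost\theta\in\NN$, a subset $D_\theta$ of its slots, called \emph{active}, and an equivalence relation $\sim$ on $D_\theta$. Two tuples $\alpha,\beta$ of letters at the same $\omega$ are \emph{compatible} for $\theta$ if
\[ \{|\alpha_l|,|\beta_l|\}\cap\{|\alpha_m|,|\beta_m|\}=\emptyset
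\quad\text{for all } l,m\in D_\theta \text{ with } l\not\sim m. \]
A tuple is \emph{admissible} if it is compatible with itself. Let $A(\Theta)$ be the algebra generated by all $F_\theta(\alpha)$ with $\alpha$ admissible for $\theta$.
\end{de}

A \emph{product} is a finite multiset of \emph{factors} $(\theta,\alpha)$ with $\alpha$ admissible. Its cost is the sum of the numbers $\cost\theta$ over its factors. In linear combinations, a product stands for its value $\prod F_\theta(\alpha)$. For compatible $\alpha,\beta$ and active slots $l\sim m$, let $\alpha^{lm},\beta^{lm}$ be the tuples obtained by interchanging the letters $\alpha_l$ and $\beta_m$. They are again admissible.

\begin{de}
A $\Pi$-stable ideal $I\subseteq A(\Theta)$ is an \emph{exchange ideal} if the following holds for all $\theta$, all compatible $\alpha,\beta$, and all $l\in D_\theta$. Modulo $I$, the element $F_\theta(\alpha)F_\theta(\beta)$ is an $R$-linear combination of the elements $F_\theta(\alpha^{lm})F_\theta(\beta^{lm})$ with $m\sim l$ and of products of cost less than $2\cost\theta$.
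\end{de}

\begin{prop}\label{prop:exchange}
There is a system $\Theta$ with $A(\Theta)=A$ for which the zero ideal, and hence every $\Pi$-stable ideal, is an exchange ideal.
\end{prop}

In the rational case we use the idea behind the Popov--Grosshans contraction of an algebra with a reductive group action \cite{Popov,Grosshans}. The general linear groups do not act on $A$, but the multilinear identities that they provide do hold there.

\begin{proof}
Taking a disjoint union of systems, we may assume that $A$ comes from a single form $F$ with slots $[d]$. In the monomial case take $F$ itself, with all slots active and pairwise inequivalent. Then $F(\alpha)F(\beta)=F(\alpha^{ll})F(\beta^{ll})$, as required.

In the rational case write $F$ as in \eqref{eq:rank}, and let
\[ C:=\QQ[t_a,\,u_{n,i,j}\mid a\in[r]^d,\ n\in[d],\ i\in[r],\ j\geq1]. \]
The $n$-th factor of $H:=\GL_r^d$ acts on the row index $i$ of the matrix $u_n$, and dually on the $n$-th index of the tensor $t$. The $n$-th factor of $\Gamma:=\GL_\infty^d$ acts on the column index $j$ of $u_n$. We use three classical facts; see \cite{Howe} and \cite[Chapter 8]{Fulton}.
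\begin{enumerate}
\item[(a)] By the first fundamental theorem, $B:=C^H$ is generated by the elements $y_{j_1,\ldots,j_d}:=\sum_a t_a\prod_n u_{n,a_n,j_n}$.

\item[(b)] The ring $C$ is a direct sum of irreducible $\Gamma$-modules, whose highest weights are tuples $\lambda=(\lambda^1,\ldots,\lambda^d)$ of partitions with at most $r$ parts. Its algebra of highest weight vectors is generated by the $t_a$ and the $i\times i$-minors in the first $i$ columns of the $u_n$, for $i\leq r$.

\item[(c)] Let $J$ be a filling of the $d$ Young diagrams of $\lambda$ with positive integers. To a column of length $i$ in the $n$-th diagram attach the minor of $u_n$ with rows $1,\ldots,i$ and with columns prescribed by $J$. Let $p(J)$ be the product of these minors. The $p(J)$ span an irreducible module $E_\lambda$ of highest weight $\lambda$. All highest weights in the kernel of the multiplication map $E_\lambda\otimes E_\lambda\to E_{2\lambda}$ are strictly below $2\lambda$ in the componentwise dominance order. For each box $l$, Sylvester's identity
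\[ p(J)p(K)=\sum_m p(J^{lm})p(K^{lm}) \]
holds, where $m$ runs over the column of $l$.
\end{enumerate}

By (b) and Hilbert's finiteness theorem for $H$, the algebra of highest weight vectors of $B$ has finitely many generators $b_\theta$, of non-zero weights $\lambda_\theta$. We include $y_{1,\ldots,1}$ among them. Fix an isomorphism from $E_{\lambda_\theta}$ to the $\Gamma$-module generated by $b_\theta$, and let $b_\theta(J)$ be the image of $p(J)$. Put
\[ \cost\lambda:=\sum_{n\in[d]}\sum_{i\in[r]}(r-i)\lambda^n_i,\qquad \cost\theta:=\cost\lambda_\theta. \]
This function of $\lambda$ is additive, and strictly increasing for dominance.

The isotypic component of $B$ of type $\nu$ is generated by its highest weight vectors. It therefore lies in the span of the elements $b_{\theta_1}(J_1)\cdots b_{\theta_c}(J_c)$ with $\sum_i\lambda_{\theta_i}=\nu$. By (c), it follows that
\begin{equation}\label{eq:exchange}
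b_\theta(J)b_\theta(K)-\sum_m b_\theta(J^{lm})b_\theta(K^{lm})
\end{equation}
is a linear combination of such elements with $\sum_i\cost\theta_i<2\cost\theta$. All of them are weight vectors for the diagonal torus of $\Gamma$. So we need only those in which, for every $n$, the $n$-th diagrams of $J_1,\ldots,J_c$ together contain the same multiset of entries as the $n$-th diagrams of $J$ and $K$.

We now define the system. The slots of $F_\theta$ are the boxes of $\lambda_\theta$. All are active, and two are equivalent if they lie in the same diagram. Take a filling $J$ that is injective on each diagram, and obtain $F_\theta$ from $b_\theta(J)$ by substituting $t_a\mapsto F_a(x_0)$, and $u_{n,i,J(l)}\mapsto f_{n,i}(x_l)$ for each box $l$ of the $n$-th diagram. The result does not depend on $J$, since $\Gamma$ contains the permutation matrices. By (a) and the torus weights, $F_\theta$ is a polynomial in the $F(x_0;x_{l_1},\ldots,x_{l_d})$ with $l_n$ in the $n$-th diagram. Hence $F_\theta(\alpha)\in A$ for admissible $\alpha$. The generator $y_{1,\ldots,1}$ gives back $F$ up to a non-zero rational scalar, so $A(\Theta)=A$.

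Finally, let $\alpha,\beta$ be compatible. Take $J,K$ injective with disjoint images, and make the same substitution in the expansion of \eqref{eq:exchange}, using the letters of $\alpha$ for the entries of $J$ and those of $\beta$ for the entries of $K$. Each $b_{\theta_i}(J_i)$ becomes some $F_{\theta_i}(\gamma)$, where the letters in the $n$-th diagram of $\gamma$ come from the $n$-th diagrams of $\alpha$ and $\beta$. By compatibility $\gamma$ is admissible. This is the required relation.
\end{proof}

\section{Noetherianity of algebras with exchange relations}\label{sec:noeth}

In view of Proposition~\ref{prop:exchange}, the next proposition yields $(N_s)$, and with it Theorem~\ref{thm:tree}.

\begin{prop}\label{prop:acc}
For every system $\Theta$, the exchange ideals of $A(\Theta)$ satisfy the ascending chain condition.
\end{prop}

We use induction on $d:=\max_\theta|D_\theta|$. The base case uses a Reynolds operator, as does Draisma's work on chirality varieties \cite{Draisma}.

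\begin{lm}\label{lm:base}
If $d=0$, then $A(\Theta)$ is $\Pi$-Noetherian.
\end{lm}

\begin{proof}
Write each $F_\theta$ as in \eqref{eq:rank}, in terms of polynomials $F_{\theta,a}$ and $f_{\theta,l,i}$. At each $\omega\in\NN^s$ introduce new variables $t_{\theta,a,\omega}$ and $r\times r$-matrices $g_{\theta,l,\omega}$ of new variables. For a letter $e$ at $\omega$ put
\[ u_{\theta,l,i}(e):=\sum_{j\in[r]}(g_{\theta,l,\omega})_{ij}\,f_{\theta,l,j}(e). \]
These polynomials and the $t_{\theta,a,\omega}$ have stem $s+1$, form finitely many $W$-orbits, and are monomials in the monomial case. By $(N_{s+1})$ they generate a $\Pi$-Noetherian algebra $C$. Let $B\subseteq C$ be generated by the elements
\[ \sum_a t_{\theta,a,\omega}\prod_l u_{\theta,l,a_l}(\alpha_l), \]
for all $\theta$, all $\omega$, and all tuples $\alpha$ at $\omega$. Since $d=0$, every tuple is admissible. Specializing the matrices $g$ to the identity and $t_{\theta,a,\omega}$ to the value of $F_{\theta,a}$ at $\omega$ thus maps $B$ equivariantly onto $A(\Theta)$.

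It suffices to find a $B$-linear projection $C\to B$. Indeed, then $IC\cap B=I$ for all ideals $I$ of $B$, so $B$ is $\Pi$-Noetherian.

In the monomial case $r=1$. Give the variables $g_{\theta,l,\omega}$ linearly independent degrees, give $t_{\theta,a,\omega}$ the degree $-\sum_l\deg g_{\theta,l,\omega}$, and give the old variables degree zero. Then $B$ is the degree-zero part of $C$.

In the rational case let one copy of $\GL_r(\QQ)$ for each $(\theta,l,\omega)$ act on the row index of $g_{\theta,l,\omega}$, and dually on the index $a_l$ of $t_{\theta,a,\omega}$. Then $C$ is an equivariant quotient of the polynomial ring in which the $t$'s and $u$'s are independent variables. Each element of that ring lies in a finite-dimensional algebraic representation over $\QQ$ on which only finitely many copies act non-trivially. Hence both rings have Reynolds operators, and invariants map onto invariants. By the first fundamental theorem, $B$ is the invariant ring of $C$, and the Reynolds operator is the required projection.
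\end{proof}

Now let $d\geq1$ and put $q:=2d^2+1$. The plan is to colour positions with $q$ colours. Positions of different colours are automatically distinct, and this will allow us to deactivate a slot.

For a product, let $w_{\theta,v}$ count the pairs consisting of a factor $(\theta,\alpha)$ and a slot $l\in D_\theta$ with $|\alpha_l|=v$. The \emph{weight} $w$ of the product consists of its cost and the vector $(w_{\theta,v})$. Order weights first by cost, and then by the monomial order of Section~\ref{sec:reduction} with rows indexed by $\Theta$. This is a well-order that is preserved by addition and by $\Pi$.

A \emph{pattern} for $\theta$ is a map $c:D_\theta\to[q]$. A \emph{conflict} of $c$ is an unordered pair of active slots $l\not\sim m$ with $c(l)=c(m)$, and $\kappa(c)$ denotes the number of conflicts. Whether a slot belongs to a conflict depends only on its colour. The pattern is \emph{bad} if $D_\theta\neq\emptyset$ and every active slot belongs to a conflict, and \emph{good} otherwise.

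A \emph{colouring} of a weight $w$ is a map $\chi:\{(\theta,v)\mid w_{\theta,v}>0\}\to[q]$. It gives each factor $(\theta,\alpha)$ of a product of weight $w$ the pattern $l\mapsto\chi(\theta,|\alpha_l|)$. So we may speak of bad factors, and of the total number of conflicts of the product. For $\kappa\in\NN$ define three $R$-submodules of $A(\Theta)$:
\begin{itemize}
\item $N(w,\chi,\kappa)$ is spanned by the products of weight less than $w$ and the products of weight $w$ with fewer than $\kappa$ conflicts;
\item $N^+(w,\chi,\kappa)$ is spanned by $N(w,\chi,\kappa)$ and the products of weight $w$ with exactly $\kappa$ conflicts and a bad factor;
\item $V(w,\chi,\kappa)$ is spanned by the products of weight $w$ with exactly $\kappa$ conflicts and no bad factor.
\end{itemize}

In the next lemma, positions that carry a large share of the weight get colours of their own. They play a role similar to that of the bad columns in \cite[Section 4]{DEKL}.

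\begin{lm}\label{lm:straighten}
The weight $w$ of any product has a colouring $\chi_w$ such that
\[ N^+(w,\chi_w,\kappa)\subseteq I+N(w,\chi_w,\kappa) \]
for all $\kappa$ and all exchange ideals $I$.
\end{lm}

\begin{proof}
Fix $\omega\in\NN^s$ and $\theta$ with $D_\theta\neq\emptyset$. Every product of weight $w$ has exactly $n:=\sum_j w_{\theta,\omega j}/|D_\theta|$ factors $(\theta,\alpha)$ with $\alpha$ at $\omega$. Suppose that $n>0$, and call $w_{\theta,v}$ the mass of the child $v$ of $\omega$. Partition the children of positive mass into singletons, and merge two classes of mass less than $n/(2d)$ for as long as possible. At the end at most one class has mass less than $n/(2d)$. The total mass is at most $dn$, so there are at most $q$ classes. Every class with more than one element has mass less than $n/d$. Give the classes distinct colours. Doing this for all $\theta$ and $\omega$ defines $\chi_w$.

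Consider a product of weight $w$ with $\kappa$ conflicts and a bad factor $(\theta,\alpha)$ at $\omega$. Each colour of this factor occurs in a conflict, and so, by admissibility, at two different positions. Its at most $d$ colours thus have total mass less than $n$. Hence some other factor $(\theta,\beta)$ at $\omega$ uses none of them. In particular, $\alpha$ and $\beta$ are compatible.

Apply the exchange relation to these two factors, for any $l\in D_\theta$. The terms of lower cost yield products of weight less than $w$, and the other terms yield products of weight $w$. In $\alpha^{lm}$ the slot $l$ no longer belongs to a conflict, and in $\beta^{lm}$ the slot $m$ belongs to none. All other slots are unchanged, so these products have fewer than $\kappa$ conflicts.
\end{proof}

Define a new system $\Theta'$, indexed by the pairs $(\theta,c)$ with $c$ a good pattern for $\theta$. Introduce new variables $\tau,\zeta$ at the root and new rows of variables $\xi_{\theta,a,v}$ for $a\in[q]$, and put
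\[ F_{\theta,c}(\alpha):=\Bigl(\tau^{\cost\theta}\,\zeta^{\kappa(c)}\prod_{l\in D_\theta}\xi_{\theta,c(l),|\alpha_l|}\Bigr)F_\theta(\alpha). \]
The active slots of $(\theta,c)$ are those that belong to a conflict of $c$, with the restriction of $\sim$. There are at most $d-1$ of them. The cost of $(\theta,c)$ is the number of unordered pairs of slots in $D_\theta$ with different colours.

The algebra $A':=A(\Theta')$ is graded by the monomials $\mu$ in the new variables; the \emph{degree} of a factor is the monomial in parentheses. Call $\mu$ \emph{pure} if it is not divisible by any $\xi_{\theta,a,v}\xi_{\theta,b,v}$ with $a\neq b$. A pure monomial encodes a triple $(w,\chi,\kappa)$: the exponent of $\tau$ is the cost, that of $\xi_{\theta,\chi(\theta,v),v}$ is $w_{\theta,v}$, and that of $\zeta$ is $\kappa$. We accordingly write $N(\mu)$, $N^+(\mu)$, and $V(\mu)$. Observe the following.
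\begin{itemize}
\item[$(*)$] If $\alpha,\beta$ are compatible for $(\theta,c)$ and the product $F_{\theta,c}(\alpha)F_{\theta,c}(\beta)$ has pure degree, then $\alpha,\beta$ are compatible for $\theta$.
\end{itemize}
Indeed, let $l\not\sim m$ in $D_\theta$. If $c(l)\neq c(m)$, then purity separates the positions in these slots. If $c(l)=c(m)$, then both slots are still active. The case $\alpha=\beta$ of $(*)$ shows that $A'_\mu=\mu V(\mu)$ for pure $\mu$.

For an exchange ideal $I\subseteq A(\Theta)$ define $I':=\bigoplus_\mu I'_\mu\subseteq A'$ by
\[ I'_\mu:=\begin{cases}
\mu\cdot\bigl(V(\mu)\cap(I+N^+(\mu))\bigr)&\text{if $\mu$ is pure,}\\
A'_\mu&\text{otherwise.}
\end{cases} \]

\begin{lm}\label{lm:newideal}
The module $I'$ is an exchange ideal of $A(\Theta')$.
\end{lm}

\begin{proof}
If $\mu\nu$ is pure, then so are $\mu$ and $\nu$, and their colourings are restrictions of that of $\mu\nu$. Hence $V(\nu)N^+(\mu)\subseteq N^+(\mu\nu)$, and it follows that $I'$ is an ideal. It is $\Pi$-stable because $\pi\mu$ is pure exactly when $\mu$ is, and then $\pi N^+(\mu)\subseteq N^+(\pi\mu)$.

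Let $\alpha,\beta$ be compatible for $(\theta,c)$, let $l$ be active for $(\theta,c)$, and let $\mu$ be the degree of $F_{\theta,c}(\alpha)F_{\theta,c}(\beta)$. If $\mu$ is not pure, then this product lies in $I'$. Otherwise $(*)$ and the exchange property of $I$ give $r_m\in R$ with
\begin{equation}\label{eq:lift}
F_\theta(\alpha)F_\theta(\beta)-\sum_{m\in D_\theta,\ m\sim l}r_mF_\theta(\alpha^{lm})F_\theta(\beta^{lm})\in I+N(\mu).
\end{equation}
All products displayed here have the same weight. The factors of the $m$-th term have patterns $c_1$ and $c_2$, where $c_1$ arises from $c$ by giving $l$ the colour $c(m)$, and $c_2$ by giving $m$ the colour $c(l)$. Since $l\sim m$, the same slots are inequivalent to $l$ and to $m$. The two changes in the number of conflicts therefore cancel, so $\kappa(c_1)+\kappa(c_2)=2\kappa(c)$.

Thus the terms with $c_1$ or $c_2$ bad lie in $N^+(\mu)$. Delete them from \eqref{eq:lift} and multiply by $\mu$. This expresses $F_{\theta,c}(\alpha)F_{\theta,c}(\beta)$, modulo $I'$, as a combination of the products $F_{\theta,c_1}(\alpha^{lm})F_{\theta,c_2}(\beta^{lm})$ with $c_1,c_2$ good.

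If $c(m)=c(l)$, then $c_1=c_2=c$ and $m$ is active for $(\theta,c)$, so this is a permitted exchange term. If $c(m)\neq c(l)$, let $n_l$ and $n_m$ be the numbers of slots with these two colours. Compared with $c$, the number of pairs of equally coloured slots changes by $n_m-(n_l-1)$ in $c_1$ and by $n_l-(n_m-1)$ in $c_2$. So the product has cost $2\cost(\theta,c)-2$, and it is permitted as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:acc}]
Lemma~\ref{lm:base} settles $d=0$. For $d\geq1$ the map $I\mapsto I'$ preserves inclusions. By Lemma~\ref{lm:newideal} and induction, it suffices to show that exchange ideals $I\subseteq J$ with $I'=J'$ are equal.

The modules $M(w,\kappa):=N(w,\chi_w,\kappa+1)$, with $w$ the weight of a product, cover $A(\Theta)$. We prove $J\cap M(w,\kappa)\subseteq I$ by induction on the lexicographically well-ordered pairs $(w,\kappa)$. Let $\mu$ encode $(w,\chi_w,\kappa)$, so that $M(w,\kappa)=V(\mu)+N^+(\mu)$. Write $f\in J\cap M(w,\kappa)$ accordingly as $f_1+f_2$. Then $\mu f_1\in J'_\mu=I'_\mu$, and Lemma~\ref{lm:straighten} gives
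\[ f\in I+N^+(\mu)=I+N(\mu). \]
So $f$ is congruent modulo $I$ to an element of $J\cap N(\mu)$. Each non-zero element of $N(\mu)$ lies in some $M(w',\kappa')$ with $(w',\kappa')<(w,\kappa)$. Hence $f\in I$.
\end{proof}

This proves Theorem~\ref{thm:tree}, and by Proposition~\ref{prop:reduction} the positive part of the Main Theorem.

\section{Toric ideals over sets that are not tree-like}\label{sec:converse}

Let $Z$ be a countable oligomorphic $G$-set. Finite sets are tree-like with $h=0$, so assume that $Z$ is infinite. Make $Z$ into a structure with one relation for each $G$-orbit on each $Z^n$. By the Ryll-Nardzewski theorem this structure is $\omega$-categorical. Its automorphism group $\overline G$ consists of the permutations that agree on each finite set with an element of $G$. A structure is \emph{monadically stable} if all expansions of its theory by unary predicates are stable. We quote three results.

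\begin{thm}\label{thm:model}
\leavevmode
\begin{enumerate}
\item[(a)] \textup{(Simon \cite{Simon}.)} If $Z$ is unstable, then there are a formula $\psi(x,y)$ with parameters and elements $p_i,q_j\in Z$, for $i,j\in\NN$, such that $\psi(p_i,q_j)$ holds if and only if $i<j$.
\item[(b)] \textup{(Baldwin--Shelah \cite[Lemma 4.2.6]{BS}, in the form of \cite[Theorem 2.1]{Braunfeld}.)} If $Z$ is stable but not monadically stable, then there are a formula $\psi(x,y,z)$ with parameters and disjoint infinite sets $Z_0,Z_1,Z_2\subseteq Z$ such that the restriction of $\psi$ to $Z_0\times Z_1\times Z_2$ is the graph of a bijection $Z_0\times Z_1\to Z_2$.
\item[(c)] \textup{(Lachlan \cite{Lachlan}, in the form of Bodor \cite{Bodor}.)} The structure $Z$ is monadically stable if and only if $\overline G$ can be built from permutation groups on finite sets by taking finite direct products, wreath products with $\Sym(\NN)$, and supergroups of finite index.
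\end{enumerate}
\end{thm}

In the sources, the witnesses in (a) and (b) lie in some model of the theory of $Z$. By L\"owenheim--Skolem we may take that model countable, and then it is isomorphic to $Z$.

The operations in (c) preserve the property of containing some $W_h$ acting on a disjoint union of levels. For products use the diagonal action, and for wreath products use $W_h\wr\Sym(\NN)=W_{h+1}$. So monadically stable sets are tree-like. Conversely, the action of $W_h$ on a union of levels is built by these operations, and monadic stability passes to reducts. The two notions therefore coincide.

\begin{lm}\label{lm:path}
Suppose that $Z$ is not tree-like. Then there are pairwise distinct elements $c_1,\ldots,c_m$, $a_0,a_1,\ldots$, $b_1,b_2,\ldots$ of $Z$, and sets $E_0,E_1\subseteq Z^3$ preserved by the stabilizer of $c=(c_1,\ldots,c_m)$, with the following property. For $\epsilon\in\{0,1\}$ and all $i,l,j\geq1$ congruent to $\epsilon$ modulo $2$,
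\[ (a_{i-1},b_i,a_i)\in E_\epsilon,\qquad\text{and}\qquad (a_{i-1},b_l,a_j)\in E_\epsilon\ \Rightarrow\ i\leq l\leq j. \]
\end{lm}

\begin{proof}
We are in case (a) or (b) of Theorem~\ref{thm:model}. Let $c$ list the parameters of $\psi$.

In case (a) the $p_i$ are pairwise distinct, and so are the $q_j$. We can thus choose $i_0<j_1<i_1<j_2<\cdots$ such that the elements $a_n:=p_{i_n}$ and $b_n:=q_{j_n}$ are distinct and avoid $c$. Then $\psi(a_i,b_l)$ holds if and only if $i<l$. Let $E_0=E_1$ consist of the triples $(x,z,x')$ that satisfy $\psi(x,z)\wedge\neg\psi(x',z)$.

In case (b) we may assume that the three sets avoid $c$, after deleting finitely many elements from $Z_0$ and $Z_1$ and shrinking $Z_2$ accordingly. Choose distinct $a_i\in Z_{i\bmod 2}$, and let $b_i\in Z_2$ correspond to the pair formed by $a_{i-1}$ and $a_i$. Let $E_1$ consist of the $(x,z,x')$ with $\psi(x,x',z)$, and $E_0$ of those with $\psi(x',x,z)$. Here $(a_{i-1},b_l,a_j)\in E_\epsilon$ even forces $i=l=j$.
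\end{proof}

The following proposition completes the proof of the Main Theorem.

\begin{prop}\label{prop:converse}
If $Z$ is not tree-like, then there are an oligomorphic $G$-set $Y$ and an equivariant monomial map $\phi:R[Y]\to R[Z]$ such that $\ker\phi$ is not generated in bounded degree and $\im\phi$ is not $G$-Noetherian.
\end{prop}

\begin{proof}
Let $X_\epsilon\subseteq Z^{m+3}$ be the union of the orbits of all tuples $(c,x,z,x')$ with distinct entries and $(x,z,x')\in E_\epsilon$. If a tuple in $X_\epsilon$ starts with $c$, then its last three entries lie in $E_\epsilon$. Let $s_0,s_1,r_0,r_1,t_0,t_1,e$ be the seven numbers $10^8+10^i$, $i\in[7]$, which we call \emph{marks}, and put $M:=10^9$.

For $\epsilon,\sigma\in\{0,1\}$, the set $Y$ contains a \emph{vertex variable} $y^\sigma_x$ for each $x\in Z$ and an \emph{edge variable} $y^{\epsilon,\sigma}_{c',x,z,x'}$ for each tuple $(c',x,z,x')\in X_\epsilon$. We call $c'$ the parameters, $x$ the source, $z$ the middle, and $x'$ the target of this edge. The set $Y$ is oligomorphic. Define
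\[ \phi(y_x^\sigma):=x^{e+\sigma},\qquad
\phi(y^{\epsilon,\sigma}_{c',x,z,x'}):=x^{s_\epsilon+\sigma}\,z^{r_\epsilon}\,(x')^{t_\epsilon+1-\sigma}\prod_{p\in[m]}(c'_p)^{pM}. \]
For $n\geq1$ the two monomials
\[ \mu_n^\sigma:=y_{a_0}^{1-\sigma}\,y_{a_n}^{\sigma}\prod_{i\in[n]}y^{\,i\bmod2,\,\sigma}_{c,a_{i-1},b_i,a_i},\qquad\sigma\in\{0,1\}, \]
are coprime, have degree $n+2$, and have the same image $\rho_n$. We claim that they are the only monomials that map to $\rho_n$.

Let $\phi(\mu)=\rho_n$. The exponent of each $a_i$ and $b_i$ in $\rho_n$ is less than $3\cdot10^8$. So the parameters of each edge in $\mu$ are a permutation of $c$, and its other entries are among the $a_i$ and $b_i$. Each of these points receives at most two marks from $\mu$, and the decimal digits of its exponent say which. Consequently, for each $i\in[n]$, exactly one edge of $\mu$ has source $a_{i-1}$, exactly one has middle $b_i$, and exactly one has target $a_i$, and each of these has $\epsilon\equiv i$ modulo $2$. No other sources, middles, or targets occur, so there are $n$ edges.

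These edges use up the total degree of $\rho_n$ in the $c_p$. So $\mu$ has just two vertex variables, one at $a_0$ and one at $a_n$. The exponent $nmM$ of $c_m$ forces $c'_m=c_m$ in every edge, and descending induction gives $c'=c$. By Lemma~\ref{lm:path}, each edge now has the shape $(c,a_{i-1},b_l,a_j)$ with $i\leq l\leq j$. Each of $i,l,j$ runs through $[n]$ exactly once, so summing over the edges gives $i=l=j$ throughout. Finally, the last digit of the exponent of every $a_i$ is $1$, so the superscript $\sigma$ of the first edge determines all other superscripts. This proves the claim.

The kernel of $\phi$ in degrees at most $D$ is spanned by differences $\nu-\nu'$ of monomials of degree at most $D$ with the same image. Suppose that $\mu_n^0-\mu_n^1$ lies in the ideal that they generate. Then $\mu_n^0=\eta\nu$ for some monomial $\eta$ and some such pair $\nu\neq\nu'$. By the claim $\eta\nu'=\mu_n^1$, so $\eta=1$ and $n+2\leq D$. Thus $\ker\phi$ is not generated in bounded degree.

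If $\im\phi$ were $G$-Noetherian, then some $\rho_n$ would lie in the ideal of $\im\phi$ generated by the orbits of the $\rho_{n'}$ with $n'<n$. Comparing monomials gives $\rho_n=\phi(\eta\cdot g\mu_{n'}^0)$ for some $n'<n$, $g\in G$, and monomial $\eta$. By the claim, $g\mu^0_{n'}$ divides $\mu_n^0$ or $\mu_n^1$. But the points that carry vertex variables are joined by $n'$ edges in $g\mu_{n'}^0$, while in $\mu_n^\sigma$ they are at distance $n$. This is a contradiction.
\end{proof}

\section{An example, and two questions about increasing maps}\label{sec:example}

For $\Inc(\NN)$, a small version of the last construction suffices. It was already known, from an example of Krasilnikov in \cite{HS}, that the image of an $\Inc(\NN)$-equivariant monomial map need not be Noetherian; our concern is the kernel. Let $K$ be a field, and take five rows of target variables $a_i,b_i,c_i,d_i,e_i$ for $i\in\NN$. Let $Y$ consist of the four $\Inc(\NN)$-orbits of variables $x_i$, $x'_i$, $y_{ij}$, $y'_{ij}$ with $i<j$, and define $\phi$ by
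\begin{equation}\label{eq:inc}
x_i\mapsto b_ie_i,\qquad x'_i\mapsto c_ie_i,\qquad y_{ij}\mapsto a_ib_ic_jd_j,\qquad y'_{ij}\mapsto a_ic_ib_jd_j.
\end{equation}

\begin{prop}\label{prop:inc}
The kernel of $\phi$ is not the radical of an ideal generated in bounded degree. In particular, it is not generated by finitely many $\Inc(\NN)$-orbits.
\end{prop}

\begin{proof}
For $n\geq1$ the kernel contains the difference of
\[ \mu:=x'_0\,y_{01}y_{12}\cdots y_{n-1,n}\,x_n\quad\text{and}\quad\mu':=x_0\,y'_{01}y'_{12}\cdots y'_{n-1,n}\,x'_n. \]
Number the variables in each monomial $0,\ldots,n+1$ as displayed. Let $p$ be the point where the variables of $\mu$ are $1$ and all others are $0$. Then $\mu-\mu'$ does not vanish at $p$. It suffices to show that all binomials in $\ker\phi$ of degree at most $n+1$ do.

Let $\nu$ be a monomial in the variables of $\mu$, with exponents $m_0,\ldots,m_{n+1}$ of which at least one is zero, and let $\phi(\nu')=\phi(\nu)$. We show that $\nu'=\nu$. The rows $a$ and $d$ determine both the number of factors $y_{ij},y'_{ij}$ in $\nu'$ and the sum of their differences $j-i$. These two numbers agree, so $j=i+1$ throughout. By the rows $a$ and $e$, the monomial $\nu'$ therefore arises from $\nu$ by replacing, for each $i$, some number $m'_i\leq m_i$ of copies of the $i$-th variable of $\mu$ with the $i$-th variable of $\mu'$. The exponent of $b_i$ gives $m'_i=m'_{i+1}$ for $0\leq i\leq n$. Since some $m_i$ is zero, all $m'_i$ are zero.
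\end{proof}

\begin{cor}
There are a $\Sym(\NN)$-equivariant monomial map as in \cite{DEKL} and an $\Inc(\NN)$-compatible monomial order for which the kernel has no finite equivariant Gr\"obner basis.
\end{cor}

\begin{proof}
Use \eqref{eq:inc} for all $i\neq j$. Order the six $\Inc(\NN)$-orbits of variables so that the two with $i>j$ are the largest, and order each orbit by the larger and then the smaller index. The resulting lexicographic order is $\Inc(\NN)$-compatible and eliminates the variables with $i>j$. A finite equivariant Gr\"obner basis would yield a Gr\"obner basis of bounded degree. Its elements in $K[Y]$ would generate the ideal of Proposition~\ref{prop:inc}, which is impossible.
\end{proof}

\end{document}
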